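# Existence of the scaling limit forces conformal invariance of planar dimer models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider dimer models on planar bipartite graphs with arbitrary positive weights, assuming no periodicity, isoradiality or symmetry. Suppose that one observable, the four-point function of monomer pairs, has a non-degenerate scaling limit, uniformly in the plane. We show that the model is then conformally invariant, after a linear change of coordinates. All correlations of monomer pairs obey Coulomb's law, and the height fluctuations converge to $1/\sqrt\pi$ times a Gaussian free field. No other exponent, constant or limiting field can occur.

## 1. Introduction

### 1.1 Conformal invariance without an exact solution

#### 1.1.1 Dimer models

Convergence of the height function to the Gaussian free field was proved by Kenyon for dominoes [Ke00, Ke01] and by de Tilière for periodic isoradial graphs [dT]. There are now many extensions, see [KOS, BLR, CLR, Hu]. Each proof starts from additional structure: an explicit inverse Kasteleyn matrix, a random walk converging to Brownian motion, or an embedding adapted to the weights.

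The constant is always $1/\sqrt\pi$, although it varies continuously once dimers interact [GMT]. It is natural to ask whether planarity alone forces this answer. In physics, scale invariance is argued to imply conformal invariance for unitary, rotation invariant theories [Po], but the implication fails in general [RC]. We prove a statement of this kind for dimers, without either assumption.

Throughout, $G$ is an infinite simple bipartite graph embedded in $\mathbb C$. Its faces are bounded by simple cycles and have bounded diameter, and a unit disc meets a bounded number of edges. The edge weights $\nu>0$ are arbitrary. A **Kasteleyn matrix** is $K(w,b)=\pm\nu(wb)$, where the signs around a face of degree $2m$ multiply to $(-1)^{m+1}$.

We fix a thermodynamic limit. Let $\Gamma_n$ be finite plane bipartite graphs with Kasteleyn matrices $K_n$, agreeing with $(G,K)$ in the disc of radius $n$. We assume that $\Gamma_n$ is connected, that each of its edges lies in some perfect matching, and that $K_n^{-1}$ converges pointwise to a **coupling function** $C$. Then $KC=CK=\mathrm{Id}$, and the Boltzmann measures converge to the measure
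$$\mu(w_1b_1,\dots,w_nb_n)=\prod_iK(w_i,b_i)\,\det[C(b_i,w_j)].\tag{1}$$

#### 1.1.2 Defects

A **black defect** is a path $bwb'$ along the boundary of a face. Inserting it means deleting $b$ and $b'$. White defects are defined symmetrically. For black defects $x_i$ and white defects $y_j$, let $Z(x_1,\dots,x_n;y_1,\dots,y_n)$ be the thermodynamic limit of the partition function with these defects, divided by the one without. The **four-point function** is the gauge invariant ratio
$$R(x,x';y,y')=\frac{Z(x,x';y,y')}{Z(x;y)\,Z(x';y')}.$$

A **blow-up** is a sequence $(o_k,r_k)$ with $o_k\in\mathbb C$ and $r_k\to\infty$. Along a blow-up, positions are measured in the coordinate $(z-o_k)/r_k$, and $x_k\to x$ means that the position of the defect $x_k$ tends to the point $x$. Our hypothesis is the following.

> **(S)** There is a function $\rho$ of four distinct points, with values in $(0,\infty)$, such that along every blow-up $R(x_k,x_k';y_k,y_k')$ is eventually defined and tends to $\rho(x,x';y,y')$ whenever the four defects tend to $x,x',y,y'$.

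Such a $\rho$ is automatically continuous, and invariant under translations and dilations. Nothing else is assumed about it.

#### 1.1.3 Height function and Gaussian free field

The increment of the centered height function $h$ along a dual path is $\sum_e\pm(\mathbb 1_e-\mu(e))$. The sum is over the edges crossed, with sign $+$ when the black vertex is on the left. We regard $h$ as constant on faces. The Gaussian free field $\mathcal F$ has covariance $-\frac1{2\pi}\log|z-z'|$ and acts on smooth, compactly supported functions of mean zero.

#### 1.1.4 Statement of result

Write $C(x,y)$ for the $2\times2$ submatrix of $C$ given by two defects. Complex numbers are identified with the real $2\times 2$ matrices by which they act.

**Theorem 1.** *Assume (S). After a real-linear change of coordinates in the plane, the following hold along every blow-up.*

1. *There are invertible matrices $g_x,g_y$, depending on $k$ and on the defect, such that $g_xC(x,y)g_y\to(x-y)^{-1}$ locally uniformly off the diagonal.*
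2. *For defects tending to distinct points,*
$$\frac{Z(x_1,\dots,x_n;y_1,\dots,y_n)}{\prod_iZ(x_i;y_i)}\longrightarrow\frac{\prod_{i<j}|x_i-x_j|^2|y_i-y_j|^2}{\prod_{i\ne j}|x_i-y_j|^2}.$$
3. *The variables $\int\varphi(z)\,h(o_k+r_kz)\,d^2z$ converge jointly, in law and in moments, to $\frac1{\sqrt\pi}\mathcal F\varphi$.*

- For uniform dominoes, (S) follows from the asymptotics of the coupling function in [Ke00]. The same computation applies to the isoradial kernel of [Ke02] when the rhombi are uniformly non-degenerate. Such asymptotics are the input of [dT]. Here their form is a conclusion.
- Part 2 is Coulomb's law for charges $\pm2$, with the exponent of Fisher and Stephenson [FS]. For particular graphs it is due to Ciucu [Ci] and Dubédat [Du].
- Using all blow-ups matters, since near-critical weights give massive limits [BMR].
- The theorem does not decide which weights satisfy (S). Independent random weights are expected to be super-rough, see [DVP], and should not satisfy it. We also do not show that convergence of the height function alone would suffice.
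- The signature $(2,2)$ of the determinant is used in [CLR] for a different map. The count of sign changes below is a version of Cauchy's lemma on polyhedra; related maximum principles appear in [KOS]. Recognizing holomorphic functions by winding numbers is in the spirit of [Gl]. The moment computation in Section 4.3 follows [Ke01, dT].

### 1.2 Outline of the paper

- Section 2: two consequences of planarity, positivity of minors and a count of sign changes.
- Section 3: identification of the limit of $C$, and proof of parts 1 and 2.
- Section 4: estimates on fluxes, and proof of part 3.

Every lemma also holds with the colors exchanged. We call this its transposed version.

## 2. Two consequences of planarity

### 2.1 Positivity of minors

**Lemma 2.** *The two vertices of each defect can be ordered so that the following hold, provided no black defect lies on the same face as a white one.*

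1. *$\det[C(x_i,y_j)]=Z(x_1,\dots,x_n;y_1,\dots,y_n)\ge0$, where $Z=0$ if a vertex is deleted twice.*
2. *Let $x=bwb'$, with $b'$ following $b$ counterclockwise around $w$. If $Z(x;y)>0$, the rows $K(w,b)C(b,y)$ and $K(w,b')C(b',y)$ form a positive basis.*
3. *If $Z(x;y)>0$ and the edge $wb$ is disjoint from $x,y$, then $|K(w,b)\,C(b,y)C(x,y)^{-1}C(x,w)|\le1$.*

*Proof.* Work in a finite graph and pass to the limit. Orient $w\to b$ when $K(w,b)>0$, and $b\to w$ otherwise. Every bounded face then has an odd number of clockwise edges.

Draw the chord $bb'$ of each defect, and orient it so that the triangle it cuts off is clockwise odd. The rest of the face is then clockwise odd too. In the notation of 2, the chord points from $b$ to $b'$ exactly when $K(w,b)K(w,b')>0$. Order each defect along its chord.

By Kasteleyn's theorem [Ka], all terms of the Pfaffian of the enlarged graph have the same sign. Extract the coefficient of the product of the chord weights. Jacobi's identity for Pfaffians gives $Z=(-1)^n\det[C(x_i,y_j)]$. Reversing the order in all white defects gives 1 and 2.

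Finally, apply $\nu(wb)\,\partial/\partial\nu(wb)$ to $\log Z(x;y)=\log\det C(x,y)$. The quantity in 3 is thus the difference of the probabilities of $wb$ without and with the defects. ∎

### 2.2 Counting sign changes

The chords of all black defects cut the plane into **cells**, one for each white vertex and one for each face. Let $F$ be a real function on black vertices. A defect $bwb'$ is a **change** if $K(w,b)F(b)$ and $K(w,b')F(b')$ have opposite signs. For a cell on which $F$ has no zero, define the index
$$i(w)=\tfrac12\#\{\text{changes around }w\}-1,\qquad i(f)=\tfrac12\big(\#\{\text{non-changes around }f\}-1\big).$$
The three cells of a white defect $wbw'$ are $w$, $w'$ and its face.

**Lemma 3.**

1. *Indices are integers. We have $i(f)\ge0$, and $i(w)\ge0$ if $KF(w)=0$. The three cells of a white defect have total index at least $-1$.*
2. *Let $F=\sum_jC(\cdot,y_j)v_j$, where the white defects $y_j$ have no cell in common. Let $S$ be a finite set of cells on which $F$ has no zero. Suppose that $S$ contains no cell of $m$ of the $y_j$, and all three cells of each of the others. Then $\sum_Si\le m-1$.*
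3. *Suppose that $F$ vanishes on a defect bounding a cell $c$, but not on all of $c$, and that $KF(c)=0$ if $c$ is white. Then one can prescribe signs on this defect so that every zero-free function with these signs, and with the sign of $F$ where $F\ne0$, has $i(c)\ge1$.*

*Proof.* 1. The Kasteleyn condition says that a face has an odd number of non-changes. If $KF(w)=0$, both signs occur around $w$. If $i(w)=i(w')=-1$, the face of the defect has at least two non-changes, hence at least three.

2\. Deleting any black vertex and any white vertex from $\Gamma_n$ leaves a graph with a perfect matching [LP, Theorem 4.1.1]. So all entries of $K_n^{-1}$ are nonzero for generic weights. Take $n$ large, and perturb the weights and the $v_j$ slightly. This gives a zero-free function on $\Gamma_n$ with the same signs on $S$.

View $\Gamma_n$ on the sphere. The outer face satisfies the Kasteleyn condition because the number of vertices is even. Black defects are as numerous as edges, and each is either a change or a non-change. By Euler's formula the indices of all cells add up to $-1$. By 1, the cells outside $S$ contribute at least $-m$.

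3\. Around a white cell, both signs already occur outside the defect. The two free signs can be chosen to give four alternations. On a face, choose the sign at $b'$ so that the arc from $b'$ to a vertex with $F\neq0$, avoiding $b$, has an odd number of non-changes. Then choose the sign at $b$ to make the defect a non-change. ∎

## 3. The scaling limit of the coupling function

### 3.1 Compactness

**Proposition 4.** *Every blow-up has a subsequence along which, for suitable $g_x,g_y\in GL_2^+(\mathbb R)$, the matrices $g_xC(x,y)g_y$ converge locally uniformly off the diagonal to a continuous kernel $P(x,y)\in GL_2^+(\mathbb R)$.*

*Proof.* The quadratic form $\det$ on real $2\times2$ matrices has signature $(2,2)$. Call a plane *positive* if the form is positive definite on it. Its orthogonal complement is then negative definite. Left and right multiplications by $SL_2$ act transitively on positive planes.

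Fix black defects tending to $x\ne x'$, and put $A(y)=L\,C(x,y)C(x',y)^{-1}L'$, where $L,L'\in GL_2^+$ may depend on $k$. Column operations and Lemma 2 give
$$\det\big(A(y)-A(y')\big)=R(x,x';y,y')\det A(y)\ge0.\tag2$$
Exchanging $y$ and $y'$ shows that $\det A(y)/\det A(y')$ converges. We normalize so that $\det A$ has a positive limit. The scalar products of values of $A$ at distinct points then have continuous limits.

Call $A$ *tame* if, whenever $y_k$ and $\tilde y_k$ tend to the same point outside $\{x,x'\}$, the sequence $A(y_k)$ is bounded and $A(y_k)-A(\tilde y_k)\to0$.

*(a) Every disc avoiding $x,x'$ contains three points whose limiting distances $\det(A(y)-A(y'))^{1/2}$ satisfy the strict triangle inequalities.* Otherwise every triple has a unique longest side, whose label is locally constant. This is impossible, since the space of triples is connected and invariant under permutations.

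*(b) If two fixed linear combinations of values of $A$ converge to a basis of a positive plane, then $A$ is tame.* Split $A=u+o$ along the plane they span and its complement. The part $u$ is determined by scalar products, so it has a continuous limit away from the points used. Moreover $|o|^2=\det u-\det A$, and (2) gives $|o(y)-o(y')|^2\le\det(u(y)-u(y'))$. This proves tameness away from the points used. By (a), we can now repeat the argument with three other points.

By (a) and (b), $A$ is tame as soon as it is bounded on some disc, and it can always be made tame by choosing $L,L'$.

Do so for one pair $(x,x')=(x_1,x_0)$, and pass to a subsequence where $A$ converges. There are $y_0,y_1$ such that $A(y_0),A(y_1)$ span a positive plane. Otherwise, as in (a), the same side of the triangle $0,A(y),A(y')$ would always be the longest. By symmetry it would be the side $A(y)A(y')$, which is false for $y'$ near $y$. Define
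$$H(x,y)=L'^{-1}\,C(x_0,y_0)\,C(x,y_0)^{-1}\,C(x,y)\,C(x_0,y)^{-1}\,L'.$$
In each variable, $H$ has the form of $A$ or its transposed form. Also $H(x,y_0)=H(x_0,y)=I$ and $H(x_1,y)=A(y_0)^{-1}A(y)$.

Now apply (b) repeatedly. First, $H(\cdot,y_1)$ is tame. Next, $H(x,\cdot)$ is tame for $x$ near $x_1$, since $I$ and $H(x,y_1)$ span a positive plane. Hence $H(\cdot,y)$ is bounded on a disc, and so tame, for every $y\notin\{x_0,y_0\}$. Then so is $H(x,\cdot)$ for every $x\notin\{x_0,y_0\}$. By Arzelà–Ascoli, $H$ has a continuous subsequential limit for distinct $x,y\notin\{x_0,y_0\}$.

Replace $(x_0,y_0)$ by two other, disjoint pairs, using the bases which $H$ provides at those defects. The new matrices $H$ are bounded on products of discs, so they are tame in each variable. Every $(x,y)$ avoids one of the three pairs, and the transition matrices converge. We obtain two oriented plane bundles over $\mathbb C$. Trivializing them gives $g_x$ and $g_y$. ∎

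For the rest of Section 3 we fix such a subsequence. The ratio of block determinants of $P$ corresponding to $R$ equals $\rho$. A **potential** is a finite sum $\sum_jP(\cdot,y_j)v_j$, and the $y_j$ are its **sources**. For a function $F$ on black vertices and a defect $x$, write $\hat F(x)=g_xF|_x\in\mathbb R^2$.

### 3.2 An argument principle

Let $\gamma$ be a circle and $f:\gamma\to\mathbb R^2\setminus\{0\}$ continuous. A sequence $F_k$ **follows** $f$ if $\limsup|\hat F_k(x_k)-f(x)|\le\frac12|f(x)|$ whenever $x_k\to x\in\gamma$. Let $W$ be the number of clockwise turns of $f$ as $\gamma$ is run counterclockwise. Set $I_\Omega=W$ when $\Omega$ is the inside of $\gamma$, and $I_\Omega=-1-W$ when it is the outside.

**Lemma 5.** *Let $\Omega$ be a side of $\gamma$, and let $F_k$ follow $f$. Assume one of the following:*

- *$F_k=\sum_jC(\cdot,y_{j,k})v_{j,k}$, where the defects tend to distinct points off $\gamma$, of which $m$ lie in $\Omega$;*
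- *$\Omega$ is the inside, $KF_k=0$ near $\overline\Omega$, and $m=0$.*

*Then $I_\Omega\ge-m$. If $m=0$ and $\hat F_k\to0$ along defects tending to $N\le2$ distinct points of $\Omega$, then $I_\Omega\ge N$.*

*Proof.* Fix two new sources on the other side of $\gamma$. Since $\rho>0$, their combinations can take arbitrary values on any two separated black defects. Adding a combination with coefficients tending to zero, we make $F_k$ vanish on the $N$ given defects.

Join $\gamma$ to the $N$ points by disjoint curves in $\Omega$. Follow each curve by a chain of defects in which consecutive ones bound a common cell, and stop at the first defect where $F_k$ vanishes. This gives $N$ separated cells as in Lemma 3.3. A further arbitrarily small combination gives these cells positive index, and removes all zeros in any given bounded region.

Let $S$ be the set of cells inside $\gamma$. We claim that $\sum_Si=W$. Granting this, the inside case follows from Lemma 3.1. The outside case follows from Lemma 3.2, applied to $S$ together with the $N$ cells.

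To prove the claim, take a white defect $y$ outside $\gamma$ and put $\eta_b=C(b,y)g_y$. On each defect $\kappa=bwb'$ write $F_k=\eta\cdot f_\kappa$, with $f_\kappa\in\mathbb R^2$. Orient $\kappa$ from $b$ to $b'$, counterclockwise around $w$. Let $\pi\alpha_\kappa\in(0,\pi)$ be the angle from $K(w,b)\eta_b$ to $K(w,b')\eta_{b'}$, as in Lemma 2.2. Let $\pi\phi(\kappa,b)\in(0,\pi)$ be the counterclockwise angle from the line $\eta_b^\perp$ to $f_\kappa$. Then
$$\mathbb 1\{\kappa\text{ is a change}\}=\alpha_\kappa-\phi(\kappa,b)+\phi(\kappa,b').$$

Up to a term independent of $F_k$, the number $2\sum_Si$ is the sum of this expression along the oriented boundary of $S$. For consecutive boundary defects $\kappa,\tilde\kappa$ meeting at $b$, the vectors $f_\kappa,f_{\tilde\kappa}$ lie on the same side of $\eta_b^\perp$. So $\pi(\phi(\tilde\kappa,b)-\phi(\kappa,b))$ is the principal increment of $\arg f_\kappa$.

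Now $f_\kappa=(P(\cdot,y)+o(1))^{-1}\hat F_k(\kappa)$, and $P(\cdot,y)$ is continuous and invertible on the disc. Hence $\sum_Si=W+\text{const}$. For $F=C(\cdot,y)v$ with generic $v$ we have $W=0$, and $\sum_Si=0$ by Lemma 3.1 and 3.2. So the constant vanishes. ∎

A **frame** for $\Omega$ is one of the matrix functions
$$P(\cdot,y)\qquad\text{or}\qquad P(\cdot,y')-P(\cdot,y)P(x',y)^{-1}P(x',y'),$$
possibly multiplied on the right by an invertible constant matrix. Here $y\neq y'$ lie on the other side of $\gamma$, and $x'\in\Omega$. The first is invertible on $\overline\Omega$. The second vanishes at $x'$, and is invertible elsewhere because $\rho>0$.

**Corollary 6** (maximum principle). *Let $\Psi$ be a frame. Let $F_k$ satisfy one of the two assumptions of Lemma 5 with $m=0$, and $\limsup|\hat F_k|\le M$ along $\gamma$. If $\Psi$ vanishes at $x'$, assume that $\hat F_k\to0$ along defects tending to $x'$. Then, for $x_k\to x\in\Omega\setminus\{x'\}$,*
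$$\limsup|\Psi(x)^{-1}\hat F_k(x_k)|\le2M\sup_\gamma\|\Psi^{-1}\|.$$
*The same bound therefore holds for potentials with no source in $\overline\Omega$.*

*Proof.* Let $n\in\{1,2\}$ be the number of sources of $\Psi$, and let $\Psi_k$ be the corresponding combination of columns of $C$. Suppose the bound fails for $v_k=\Psi(x)^{-1}\hat F_k(x_k)$, with $v_k/|v_k|\to v$. Then $(\Psi_kv_k-F_k)/|v_k|$ follows $\Psi v$ and has $n$ asymptotic zeros in $\Omega$. So $I_\Omega\ge n$.

Lemma 5 applied to $\Psi_kv$ on the other side gives an index at least $-n$ there. But the two indices add up to $-1$. ∎

### 3.3 Sending the sources to infinity

For large $d>0$, put $B(x)=P(x,d)^{-1}P(x,-d)$ and
$$\Phi_d(x)=P(x,d)P(0,d)^{-1},\qquad A_d(x)=P(0,d)\big(B(x)-B(0)\big)\big(B(1)-B(0)\big)^{-1}P(0,d)^{-1}.$$
The columns of $\Phi_d$ and of $\Phi_dA_d$ are potentials. Also $A_d(0)=0$ and $A_d(1)=I$.

**Lemma 7.** *Every sequence $d\to\infty$ has a subsequence along which $\Phi_d\to\Phi$ and $A_d\to A$ locally uniformly on $\mathbb C$. The limit $\Phi$ is invertible. Moreover $\det(A(x)-A(x'))=q(x-x')$, where $q>0$ off the origin and*
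$$q(x-x')=\lim\frac{\rho(x/d,\,x'/d;\,1,-1)}{\rho(1/d,\,0;\,1,-1)}.\tag3$$

*Proof.* Let $x,x'$ range over a compact set containing $0$ and $1$, surrounded by a circle $\gamma$. We use the transposed Corollary 6 outside $\gamma$, in the variable $y$.

Take the frame $P(0,\cdot)$ and the rows of $P(x,\cdot)$ or of $P(x,\cdot)-P(x',\cdot)$, and evaluate at $y=d$. This shows that $\Phi_d$ is bounded and equicontinuous. The frame $P(x,\cdot)$ shows that $\Phi_d^{-1}$ is bounded. Pass to a subsequence with $\Phi_d\to\Phi$.

For $x\ne x'$, the function
$$s_{x,x'}(y)=P(x,y)-P(x,d)P(x',d)^{-1}P(x',y)$$
is a transposed frame vanishing at $y=d$. It converges on $\gamma$, and its limit is invertible there. Indeed, for a row vector $v\ne0$, the map $y\mapsto vP(x,y)P(x',y)^{-1}$ is continuous and injective, because $\rho>0$. It is therefore open, so its values at $y=d\to\infty$ cannot approach its value at a point of $\gamma$.

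We have
$$A_d(x)-A_d(x')=\Phi_d(x)^{-1}\,s_{x,x'}(-d)\,s_{1,0}(-d)^{-1}\,\Phi_d(1).$$
With the frame $s_{1,0}$, Corollary 6 shows that $A_d$ is bounded and equicontinuous. With the frame $s_{x,x'}$, it shows that $(A_d(x)-A_d(x'))^{-1}$ is bounded. So a subsequential limit $A$ exists, and $\det(A(x)-A(x'))>0$.

Next, $\det(B(x)-B(x'))=\rho(x,x';d,-d)\det B(x')$. The quotient $\det B(x')/\det B(0)$ is a ratio of values of $\rho$. By dilation invariance and continuity of $P$, it tends to $1$. Thus $\det(A(x)-A(x'))$ equals the right side of (3).

It remains to see that this depends only on $x-x'$. Put
$$S_t(\xi)=P(\xi,-1-t)-P(\xi,1-t)P(\xi',1-t)^{-1}P(\xi',-1-t).$$
Apply Corollary 6 inside $|\xi|=\frac12$, with the frame $S_0$, to the columns of $S_t-S_0$. As $t\to0$, we get $S_0(\xi)^{-1}S_t(\xi)\to I$ uniformly over distinct $\xi,\xi'$ of modulus at most $\frac14$. Taking determinants and using translation invariance,
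$$\frac{\rho(\xi+t,\xi'+t;1,-1)}{\rho(\xi,\xi';1,-1)}=\frac{\rho(\xi,\xi';1-t,-1-t)}{\rho(\xi,\xi';1,-1)}\longrightarrow1$$
uniformly. Hence (3) is translation invariant. ∎

**Lemma 8.** *For some sequence $d\to\infty$, depending only on $\rho$, the function $q$ is a positive definite quadratic form.*

*Proof.* Let $\mathcal Q$ be the set of all limits (3). It is compact for locally uniform convergence, and stable under $q\mapsto q(\lambda\,\cdot)/q(\lambda)$ for $\lambda>0$.

For $q\in\mathcal Q$, all translates of $q$ lie in the span of $1$, $\det A$ and the four entries of $A$. A continuous function whose translates span a finite dimensional space is real analytic [AK]. Letting $\lambda\to0$ and using compactness, the lowest homogeneous Taylor term of $q$ belongs to $\mathcal Q$ after normalization. It is therefore positive off the origin, of even degree $D\geq2$.

No directional derivative annihilates this term. So its derivatives of order $1$ span a space of dimension $2$, and so do those of order $D-1$. If $D\ge4$, its translates span a space of dimension at least $D+3\ge7$. The bound is $6$, so $D=2$. ∎

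### 3.4 Proof of parts 1 and 2

Change coordinates linearly so that $q(z)=|z|^2$. The scalar product of $A(x)$ and $A(x')$ is then $\operatorname{Re}(x\bar x')$. Since the complement of a positive plane is negative definite, $A(s+it)=sI+tJ$, where $\det J=1$ and $\operatorname{tr}J=0$. Thus $J^2=-I$.

Trivialize the black bundle by $\Phi$, and identify $(\mathbb R^2,J)$ with $\mathbb C$. All functions $a+bz$ are now locally uniform limits of potentials with sources $\pm d$. Constants need only the source $d$. Lemma 5, applied to approximations of $z$, shows that $W$ is the usual winding number in this identification.

Let $f=P(\cdot,y)v$ with $v\neq0$, and take a circle not surrounding $y$. For $x'$ inside it, apply Corollary 6 to $f-\Phi_d\Phi_d(x')^{-1}f(x')$, with the frame $\Phi_d\,(A_d-A_d(x'))$. Letting $d\to\infty$ shows that $f$ is locally Lipschitz off $y$.

Suppose that $\partial_{\bar z}f\ne0$ at a point of differentiability. For suitable $a,b$, the function $f-a-bz$ then has winding number $-1$ on a small circle. So do the potentials approximating it, which contradicts Lemma 5. Hence $f$ is holomorphic on $\mathbb C\setminus\{y\}$.

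On circles centered at $y$, Lemma 5 applied to both sides gives $W=-1$ for $f$. It gives $W\in\{-1,0\}$ for $f-a$, whenever this function has no zero on the circle. So $f$ is injective on $\mathbb C\setminus\{y\}$, and is a Möbius map. Having no zero there and winding number $-1$, it equals $c(y,v)/(x-y)$.

The map $v\mapsto c(y,v)$ is a real-linear isomorphism, continuous in $y$. Absorbing it in $g_y$ gives $P(x,y)=(x-y)^{-1}$.

The change of coordinates depends only on $\rho$, and every blow-up has a subsequence with this limit. This proves part 1. A complex matrix has real determinant equal to the squared modulus of its complex determinant. So part 2 follows from Lemma 2.1 and Cauchy's determinant formula. ∎

## 4. Convergence of the height function

Height correlations are sums of products of $C$ along long paths. The error in part 1 cannot simply be summed along them, since we have no bounds on the weights. We control these sums by a second compactness argument.

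### 4.1 Charts

By part 1, there is a function $\delta(r)\to0$ such that every disc $B(o,r)$ with $r\ge r_0$ has a **chart**. This is a choice of matrices $g_x,g_y$ on $B(o,r/\delta(r))$ with
$$\|g_xC(x,y)g_y-r/(x-y)\|\le\delta(r)\qquad\text{for }|x-y|\ge\delta(r)\,r.$$
Here positions are not rescaled. We fix these charts and use them along all blow-ups. For a kernel $M(b,w)$, write $\hat M(x,y)=g_xM(x,y)g_y$.

Compare the chart $g$ of $B(o,r)$ with the chart $g'$ of $B(o',\lambda r)$, where $\lambda$ is fixed and $|o-o'|=O(r)$. As $r\to\infty$, uniformly within distance $O(r)$ of $o$,
$$\|g'_xM(x,y)g'_y\|=(\lambda+o(1))\,\|g_xM(x,y)g_y\|.\tag4$$
To see this, complete $x$ to four points with non-real cross-ratio. The product $\hat C(x,y)\hat C(x',y)^{-1}\hat C(x',y')\hat C(x,y')^{-1}$ tends to the same non-real number in both charts, and its two versions are conjugate under $g'_xg_x^{-1}$. Hence $g'_xg_x^{-1}=\mu_x(I+o(1))$ with $\mu_x\in\mathbb C^*$. Comparing the two versions of $\hat C(x,y)$ gives $g_y^{-1}g_y'=\lambda\mu_x^{-1}(I+o(1))$ for separated $x,y$. So $\mu_x$ is asymptotically independent of $x$, and (4) follows.

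### 4.2 Fluxes

Call $M$ a **bi-solution** on an open set if $KM=0$ and $MK=0$ there. The flow $K(w,b)M(b,w)$ is then divergence free. Its flux through a dual path $\pi$ is
$$\Theta_\pi(M)=\sum_{wb\text{ crossed by }\pi}\pm K(w,b)M(b,w).$$
Let $N(r)$ be the supremum of $|\Theta_\pi(M)|$ over all $o$, all paths in $B(o,r)$, and all bi-solutions on $B(o,2r)$ with $\|\hat M\|\le1$ in the chart of $B(o,r)$.

**Lemma 9.** *If $r_0$ is large enough, $N(r)\le\mathrm{const}\cdot r^2$.*

*Proof.* Let $wb$ be an edge at rescaled position $z$. Choose defects $x\ni b$ and $y\ni w$. Let $\eta_b$ and $\eta_w$ be the corresponding row of $g_x^{-1}$ and column of $g_y^{-1}$, so that $|M(b,w)|\le|\eta_b||\eta_w|$.

Take defects $x',y'$ at the rescaled positions $z+\zeta$ and $z-\zeta$, where $|\zeta|=1$. Then
$$C(b,y')C(x',y')^{-1}C(x',w)=\eta_b\big(2/\zeta+o(1)\big)\eta_w.$$
Choose $\zeta$ so that the main term is $2|\eta_b||\eta_w|$. Lemma 2.3 gives $|K(w,b)||\eta_b||\eta_w|\le1$. We may take $\pi$ simple, and it then crosses $O(r^2)$ edges. ∎

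**Proposition 10.** *The function $N$ is bounded. Along any blow-up, let $M_k$ be bi-solutions on an open set $U$, with $\hat M_k$ converging locally uniformly on $U\times U$ to a continuous $m$. If $\pi_k$ approximates a polygonal path $\pi\subset U$, then*
$$\Theta_{\pi_k}(M_k)\longrightarrow\epsilon\int_\pi\operatorname{tr}\Big(m(z,z)\,\frac{dz}{2\pi i}\Big),$$
*where $\epsilon=\pm1$ is a universal sign and $\operatorname{tr}$ is the real trace.*

*Proof.* Put $n_k=1+\sup_{r_0\le s\le r_k}N(s)$. By (4), inside a disc of fixed rescaled radius $\lambda\le1$,
$$|\Theta(M)|/n_k\le(\lambda+o(1))\sup\|\hat M\|,\tag5$$
the supremum being taken on the doubled disc.

Take defects $x^*,y^*$ at rescaled position $d_k$, where $d_k\to\infty$ slowly. For a real $2\times2$ matrix $a$, the bi-solution
$$M^a_k(b,w)=-d_k^2\,C(b,y^*)g_{y^*}\,a\,g_{x^*}C(x^*,w)$$
satisfies $\hat M_k^a\to a$. By (5), along a subsequence, its flux from $0$ to $z$ divided by $n_k$ converges to $\operatorname{tr}(aX(z))$. Here $X$ is a Lipschitz matrix function on $\mathbb C$.

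Cut $\pi$ into pieces of length $\lambda$. On a piece starting at $z$, apply (5) to $M_k-M_k^{m(z,z)}$. Letting $\lambda\to0$ gives
$$\Theta_{\pi_k}(M_k)/n_k\longrightarrow\int_\pi\operatorname{tr}\big(m(z,z)\,dX\big).\tag6$$

Replace one of the two far defects in $M^a_k$ by a defect at a fixed point $p$, and drop one factor $\pm d_k$. This gives bi-solutions off $p$ with $m(z,z)=(z-p)^{-1}a$, or with $m(z,z)=a(p-z)^{-1}$. Their flux vanishes on contours not surrounding $p$.

Write $Xv=Tv+O\bar v$ for $v\in\mathbb C$, and let $f=(z-p)^{-1}$. Since $a$ is arbitrary, (6) gives
$$\oint f\,dT=\oint f\,dO=\oint\bar f\,dO=0$$
on these contours. By Stokes' formula, $T$ is holomorphic and $O$ is constant. As $T$ is entire and Lipschitz, $dX=c\,dz$ for some $c\in\mathbb C$.

Now take a contour surrounding $p$, with the white defect at $p$. Since $KC=\mathrm{Id}$, the flux tends to $\epsilon\operatorname{tr}a$. Comparing with (6),
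$$2\pi i\,c=\epsilon\lim1/n_k.\tag7$$

Suppose that $N$ is unbounded. By Lemma 9 we can choose $r_k\to\infty$ with $n_k\to\infty$, together with centers, paths and bi-solutions such that $\|\hat M_k\|\le1$ and $|\Theta_{\pi_k}(M_k)|\ge n_k/4$.

Apply Corollary 6, with a frame vanishing at $x'$, to a bounded solution minus an approximate constant with the same value at $x'$. This shows that bounded solutions are asymptotically locally Lipschitz. Using it in each variable, $\hat M_k$ converges along a subsequence on the open disc of radius $2$. The flux depends only on the endpoints, so (6) applies. But (7) gives $c=0$, which is a contradiction.

Hence $n_k$ is bounded, and (6) and (7) give the stated limit. ∎

### 4.3 Moment formula

Let $X_1,\dots,X_n$, $n\geq2$, be the increments of $h$ along paths approximating disjoint polygonal paths $\pi_j$ from $u_j$ to $v_j$. By (1), their joint cumulant is
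$$(-1)^{n-1}\sum_{\sigma\text{ an }n\text{-cycle}}\ \sum_{e_1,\dots,e_n}\ \prod_j\pm K(w_j,b_j)\,C(b_j,w_{\sigma(j)}),\tag8$$
where $e_j=w_jb_j$ runs over the edges crossed by the $j$-th path.

For fixed $\sigma$, sum over the paths one at a time. Each sum is the flux of a bi-solution near that path. Proposition 10 applies at every step, and shows that (8) tends to
$$(-1)^{n-1}\epsilon^n\,2\operatorname{Re}\int_{\pi_1}\!\!\cdots\!\int_{\pi_n}\ \sum_\sigma\prod_j\frac{dz_j}{2\pi i\,(z_j-z_{\sigma(j)})}.$$

For $n\ge3$ the integrand vanishes. Indeed, inserting $z_1$ between consecutive points $z_a,z_b$ of a cycle on the other indices multiplies its term by $\frac1{z_a-z_1}+\frac1{z_1-z_b}$, and these factors sum to zero around the cycle. For $n=2$ the limit is
$$-\frac1{2\pi^2}\log\left|\frac{(v_1-v_2)(u_1-u_2)}{(v_1-u_2)(u_1-v_2)}\right|.$$
So all moments of height increments between distinct points converge to those of $\mathcal F/\sqrt\pi$.

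### 4.4 Proof of part 3

**Lemma 11.** *Let $\theta>0$. If the points $u_j,v_j$ lie in a fixed rescaled disc and have minimal mutual distance $\delta$, then*
$$\Big|\mathbb E\prod_{j=1}^n\big(h(v_j)-h(u_j)\big)\Big|\le\mathrm{const}\cdot\max(\delta,1/r_k)^{-\theta}.$$

*Proof.* Let $\beta>0$ be small, and iterate (4) with $\lambda=\frac12$. There is $r_1$ such that, for $r_1/r_k\le s\le1$, passing to a chart of rescaled radius $s$ multiplies norms by a factor between $s^{1+\beta}$ and $s^{1-\beta}$, up to constants. So, in the chart of the blow-up and at scales above $r_1/r_k$,
$$\|\hat C(x,y)\|\lesssim|x-y|^{-1-\beta},\qquad|\Theta(M)|\lesssim s^{1-\beta}\sup\|\hat M\|\quad\text{in a disc of radius }s.\tag9$$

Assume first that $\delta r_k$ exceeds a large constant. Choose a direction making an angle bounded below with all differences of the $2n$ points. Draw a long segment from each point in nearly this direction, tilted so that the segments diverge. The point at distance $t$ along one segment is then at distance $\gtrsim t+\delta$ from the others.

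Write each increment as a sum of two increments along segments and one between their far ends, and expand the cumulants by multilinearity. In each term, the far ends can be joined by paths of bounded length which stay at distance $\gtrsim1$ from each other and from the segments present in that term.

Cut each path into $O(1+|\log\delta|)$ pieces. Each piece can be taken to lie in a disc of radius $\gtrsim\delta$ that is small compared with its distance to the other paths. By (9), each choice of pieces contributes $O(\delta^{-2n\beta})$ to (8). Taking $\beta$ small proves the bound for cumulants, hence for moments.

For smaller $\delta$, let $X$ be one increment and $p$ an even integer. Move the endpoints of $p$ copies of $X$ by bounded unscaled distances, so that the first case applies. Each copy changes by $O(1)$. Hence $\mathbb EX^p\lesssim r_k^\theta+\mathbb E|X|^{p-1}$, and so $\mathbb EX^p\lesssim r_k^\theta$. Hölder's inequality finishes the proof. ∎

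Let $\varphi_1,\dots,\varphi_n$ be test functions of mean zero, and fix distinct points $u_j$ outside their supports. The mixed moment of the variables in part 3 equals
$$\int\prod_j\varphi_j(v_j)\ \mathbb E\prod_j\big(h(v_j)-h(u_j)\big)\ d^2v_1\cdots d^2v_n.$$
The integrand converges off the diagonals by Section 4.3, and is dominated by Lemma 11 with $\theta=1$. So all moments converge to those of $\mathcal F/\sqrt\pi$. A Gaussian law is determined by its moments, and Theorem 1 is proved. ∎
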